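# On the existence of the gravity dual of strongly coupled charged plasma

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fluid-gravity expansion of five-dimensional Einstein–Maxwell–Chern–Simons theory is shown to be asymptotic to exact solutions. For analytic flows at non-zero temperature, with a curved boundary metric and an external gauge field, the $n$-th term is bounded by $C^{n+1}n!$, and factorial growth does occur. Let $\epsilon$ be the ratio of the microscopic scale to the scale of the flow. The series truncated at an order proportional to $1/\epsilon$ lies within $e^{-c/\epsilon}$ of a smooth solution of the full nonlinear field equations. This solution covers a boundary region of size proportional to $1/\epsilon$ and extends from the boundary through the outer horizon. Its event horizon is located to the same accuracy.

## 1 Introduction

Fluid-gravity duality [1] assigns a slowly varying black brane to a flow of strongly coupled plasma. The geometry is built as a formal series in gradients, and so is its event horizon [2]. For plasma with a conserved charge the series was computed to second order in [3, 4]. Plewa and Spaliński [5] allowed a weakly curved boundary and located the horizon at that order. Megías and Pena-Benitez [6] included external electromagnetic fields and the gravitational anomaly, also at second order.

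Less is known at higher orders. Formal discussions of the general order include [7, 8], and the charged case has been treated to all orders at linear level in the amplitude [9]. Factorial divergence was observed numerically for Bjorken flow [10] and analysed in linear response theory [11]. For nonlinear longitudinal flows, [12] showed that factorial growth is consistent with the Einstein equations, without establishing that it occurs or that it is an upper bound.

These works do not show that the series approximates a solution of the field equations. The known existence theorems for asymptotically AdS spacetimes do not show this either. They give vacuum solutions near the boundary [13] or locally in time [14], whereas hydrodynamics requires control across the horizon for times of order $1/\epsilon$. The analogous question for the Boltzmann equation was answered by Caflisch [15]. To my knowledge it has remained open in gravity, even without charge.

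This article answers it for analytic flows in the theory of [5], with an external gauge field added. The expansion is bounded at every order, and optimal truncation then leaves an exponentially small error in the field equations. That error is removed in two steps. The equations are first solved inwards from the boundary, up to an exponentially thin layer at the horizon. The remaining mismatch is then evolved in time. The redshift keeps it away from the boundary, so no initial-boundary value problem has to be solved.

Several tools are borrowed. The coordinates and the splitting of the equations are those of the Bondi–Sachs scheme, in the form used in [16]. The norm on formal series is a variant of that of Boutet de Monvel and Krée [17], and the radial integration is a Cauchy–Kovalevskaya argument in the spirit of [13, 18].

Section 2 recalls the bulk theory. Section 3 describes the form of the solution and states the results. Sections 4 and 5 construct and bound the expansion, section 6 constructs the exact solution, and section 7 determines its causal structure. Section 8 discusses limitations. Two technical arguments are given in the appendices.

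## 2 The bulk theory and its black branes

With unit AdS radius and the conventions of [5], the field equations are

$$
\begin{aligned}
\mathcal E_{AB}&\equiv R_{AB}+4g_{AB}-2F_{AC}F_B{}^C+\tfrac13 g_{AB}F^2=0,\\
M^A&\equiv\nabla_BF^{AB}+\kappa\,\epsilon^{ABCDE}F_{BC}F_{DE}=0 .
\end{aligned}\tag{2.1}
$$

The coupling $\kappa$ is arbitrary. For any fields one has the identities

$$
\nabla_AM^A=0,\qquad \nabla^A\big(\mathcal E_{AB}-\tfrac12g_{AB}\mathcal E^C{}_C\big)=2F_{BC}M^C. \tag{2.2}
$$

The Chern–Simons term drops out because $d(F\wedge F)=0$ and $F\wedge F\wedge F=0$.

Write $z=1/r$. The black brane with outer horizon at $r=1$ is

$$
ds^2=2\,dv\,dr-V_0\,dv^2+r^2dX^idX^i,\qquad A=-\tfrac{\sqrt3}{2}qz^2\,dv, \tag{2.3}
$$

$$
V_0=r^2f_0,\qquad f_0=1-mz^4+q^2z^6=(1-z^2)(1+z^2-q^2z^4),\qquad m=1+q^2 .
$$

Its temperature is given by $4\pi T=V_0'(1)=4-2q^2$, and $q^2<2$ is assumed throughout. The inner horizon is at $r_-^2=\frac12(\sqrt{1+4q^2}-1)$.

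## 3 General form of the solution

### 3.1 The gradient expansion

Let $X^\mu=(v,X^i)$, and let $x^\mu=(t,x^i)=\epsilon X^\mu$ be the slow coordinates. Tensor components refer to $X^\mu$, while $\partial_\mu=\partial/\partial x^\mu$. A prime denotes $\partial_r$, and $\theta=z\partial_z$. The fields are taken in the form

$$
ds^2=2\,dv\,dr-V dv^2+G_{ij}(dX^i+\beta^idv)(dX^j+\beta^jdv),\qquad A=A_\mu dX^\mu , \tag{3.1}
$$

with $V=r^2f$ and $G_{ij}=r^2\gamma_{ij}$. The unknowns $\Phi=(\gamma_{ij},\beta^i,f,A_\mu)$ depend on $r$ and $x$. The inverse metric is $2\partial_rD+V\partial_r^2+\epsilon^2G^{ij}\partial_i\partial_j$, where $D=\epsilon(\partial_t-\beta^i\partial_i)$. The form (3.1) is preserved by shifts $r\to r+\lambda(x)$.

The data are real analytic near $x=0$ and consist of:

- a boundary metric $h=-dt^2+h_{ij}(x)dx^idx^j$ with $h_{ij}(0)=\delta_{ij}$;
- a boundary gauge field $a_\mu(x)$;
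- initial values $\psi_{\rm in}(x^i)$ for the densities of energy, momentum and charge (normalised in section 4.2), equal at $x=0$ to those of (2.3).

Any analytic flow with $T>0$ has this form near any of its points. One uses Gaussian coordinates based on a slice orthogonal to the velocity at that point, and rescales $\epsilon$.

Fix a radius $r_*\in(r_-,1)$ and an integer $k\ge1$. Below, $C$, $K$ and $c$ denote positive constants independent of $\epsilon$ and $n$.

**Theorem 1.** *The data determine a formal solution $\Phi=\sum\epsilon^n\Phi_n$ of (2.1), regular for $r\ge r_*$, and a formal null hypersurface $r=r_H=\sum\epsilon^nr_{H,n}(x)$ with $r_{H,0}(0)=1$. On a neighbourhood of $x=0$ independent of $n$, and uniformly up to the boundary,*

$$
|\Phi_n|+|r_{H,n}|\le C^{n+1}\,n!\,.
$$

*The coefficients of the boundary stress tensor and current obey the same bound. In general $n!$ cannot be replaced by $(n!)^s$ with $s<1$.*

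**Theorem 2.** *There are neighbourhoods $U'\subset U$ of $x=0$ and constants $c_0,c>0$ with the following property. Let $\epsilon$ be small, and let a bar denote truncation at order $N=\lfloor c_0/\epsilon\rfloor$. Then (2.1) has a smooth solution $(g,A)$ on $\{r>r_*,\ x\in U\}$ such that:*

1. *Its boundary metric and gauge field are exactly $h$ and $a$. Its stress tensor and current are exactly the truncated series.*
2. *In the coordinates $(z,X^\mu)$, the differences $z^2(g-\bar g)$ and $A-\bar A$ are $O(e^{-c/\epsilon})$, together with up to $k$ derivatives $\theta$ and $\epsilon\partial_\mu$.*
3. *Over $U'$, every point with $r\ge\bar r_H+e^{-c/\epsilon}$ can send a signal to the boundary, and no point with $r\le\bar r_H-e^{-c/\epsilon}$ can.*

### 3.2 The field equations

The fourteen equations $\mathcal E_{rr}=\mathcal E_{ri}=\mathcal E_{ij}=M^\mu=0$ will be called the main equations. In terms of the null vector $\ell=\nabla v=\partial_r$, they say that $\mathcal E$ vanishes on $\ell^\perp$ and that $M$ is parallel to $\ell$.

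Put $E=A_v'-\beta^iA_i'$ and $|A'|^2=G^{ij}A_i'A_j'$. Omitting terms with boundary derivatives, one has

$$
\begin{aligned}
\mathcal E_{rr}&=-(\log\sqrt G)''-\tfrac14{\rm tr}\,(G^{-1}G')^2-2|A'|^2,\\
\mathcal E_{ri}&=\frac{(\sqrt G\,G_{ij}\beta'^j)'}{2\sqrt G}+2EA_i',\\
G^{il}\mathcal E_{lj}&=-\frac{(\sqrt G\,VG^{il}G'_{lj})'}{2\sqrt G}-\tfrac12\beta'^iG_{jl}\beta'^l-2VG^{il}A'_lA'_j+\big(4+\tfrac23V|A'|^2-\tfrac23E^2\big)\delta^i_j,\\
M^v&=\frac{(\sqrt G E)'}{\sqrt G},\qquad
M^i+\beta^iM^v=-\frac{(\sqrt G\,VG^{ij}A_j')'}{\sqrt G}-E\beta'^i .
\end{aligned}\tag{3.2}
$$

Only two properties of the full equations are needed.

**(a)** The omitted terms do not contain $V$. This is the usual nested structure [16]. The components $R_{rr}$ and $R_{ri}$ involve only $G$ and $\beta$. The component $R_{ij}$ contains $V$ only through the transverse second fundamental form, whose $V$-dependent part is $\frac14VG'_{ij}$. That form enters linearly, either differentiated in $r$ or multiplied by $G^{-1}G'$. In the Maxwell terms, $V=g^{rr}$ multiplies only radial derivatives of $A$.

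**(b)** The equations are regular in terms of $\theta$ and $z\epsilon\partial_\mu$. Indeed, with $\hat g=z^2g$,

$$
z^2({\rm Ric}+4g)=z^2\widehat{\rm Ric}+3z\hat\nabla\hat\nabla z+\big(z\hat\Box z-4|dz|^2_{\hat g}+4\big)\hat g .
$$

Consider the components of $z^2\mathcal E_{AB}$ and $z^{-2}M^A$ in the coordinates $(z,X^\mu)$. They are analytic functions of $z$ and of up to two derivatives $\theta$, $z\epsilon\partial_\mu$ of $\Phi$, and they have no denominators other than powers of $\sqrt{\det\gamma}$. The gauge field enters the Einstein equations as $z^2$ times a quadratic form in $\theta A$ and $z\epsilon\partial A$.

The main equations, normalised as in (b), are denoted by $\mathcal P(\Phi)=0$.

### 3.3 The constraints

Define $\mathcal C=\sqrt G\,M^r$ and $\mathcal C_\mu=\sqrt G\,\mathcal E^r{}_\mu$.

**Lemma 1.** *Suppose that the main equations hold, that $\nabla\cdot\ell\ne0$, and that $\Phi$ tends to the boundary data. Then $\mathcal C$ and $\mathcal C_\mu$ have limits as $r\to\infty$. If these limits vanish, all of (2.1) holds.*

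*Proof.* The main equations give $\mathcal E_{AB}=\ell_A\xi_B+\ell_B\xi_A$ for some $\xi$. Since $\ell$ is null and affinely geodesic, contracting the second identity in (2.2) with $\ell$ gives $(\nabla\cdot\ell)(\ell\cdot\xi)=0$. Thus $\xi_r=0$. The remaining identities become

$$
\mathcal C'=0,\qquad \mathcal C_i'=-2\,\mathcal CA_i',\qquad \mathcal C_v'=-2\,\mathcal CA_v'-\epsilon\,\partial_i(G^{ij}\mathcal C_j).
$$

Because $A$ has a limit and $G^{ij}=O(r^{-2})$, these can be integrated to infinity in turn. Zero limits force $\mathcal C=\mathcal C_\mu=0$, and hence $M=0$ and $\xi=0$. ∎

The same proof applies to formal series, coefficient by coefficient.

## 4 The solution to all orders

### 4.1 Terms fixed by the sources

Spatial indices of corrections, and of the equations, are referred from now on to an analytic orthonormal frame of $h_{ij}$. A correction is written as $w=(\sigma,\pi_{ij},\delta\beta^i,\delta f,\delta A_\mu)$, where $\delta\gamma_{ij}=2\sigma\delta_{ij}+\pi_{ij}$ and $\pi$ is traceless.

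At $\epsilon=0$ the boundary values $\Phi_\partial=(h_{ij},0,1,a_\mu)$ solve (3.2). The linearisation $I$ of $\mathcal P$ about them is independent of $x$ and triangular. Up to constant factors, its diagonal entries are

$$
\theta(\theta-1)\ \text{ on }\sigma,\qquad \theta(\theta-4)\ \text{ on }\pi,\delta\beta,\qquad \theta-4\ \text{ on }\delta f,\qquad \theta(\theta-2)\ \text{ on }\delta A . \tag{4.1}
$$

Such operators map $z^l\,\mathbb C[\log z]$ onto itself. Solving successively in powers of $z$, with a fixed linear choice of particular solutions, gives

$$
\Phi_{\rm loc}=\Phi_\partial+\sum_{l=1}^4z^l\,\Phi^{(l)}(x,\epsilon,\log z),\qquad \mathcal P(\Phi_{\rm loc})=O(z^{9/2}).
$$

The $\Phi^{(l)}$ are analytic in $x$, polynomial in $\epsilon$ and $\log z$, and zero at $\epsilon=0$. The equation $\mathcal E_{rr}=0$ has no source at $l=1$, so one may take $\sigma=0$ at that order. This fixes the shift of $r$, and $\Phi^{(1)}$ then contains no logarithm.

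### 4.2 The radial problem

Choose $1/r_*<z_1<z_2<1/r_-$. Let $\Omega$ be the interior of the convex hull of $z=0$ and a small disc around $z_2$. The disc is taken so small that $z=1$ is the only zero of $f_0$ in $\overline\Omega$.

Let $\mathsf X$ be the Banach space of corrections, holomorphic on $\Omega$, of the form

$$
(\pi,\delta\beta,\delta f)=z^4(\pi_4,\beta_4,f_4)+O(z^{9/2}),\qquad \sigma=O(z^{9/2}),\qquad \delta A_\mu=z^2j_\mu+O(z^{5/2}).
$$

The norm is the sum of the moduli of the constants and the weighted suprema of the remainders. It includes two $\theta$-derivatives of each remainder, but only one for $\delta f$. Holomorphy at $z=1$ expresses regularity at the horizon.

Let $\mathsf Z$ be the space of holomorphic sources that are $O(z^{9/2})$ in the Einstein equations and $O(z^{5/2})$ in the Maxwell equations, with the weighted supremum norm.

Define $\tau_{\mu\nu}$ as the $h$-traceless part of $-f_4dt^2+2\beta_{4i}\,dt\,dx^i+\pi_{4ij}dx^idx^j$. The densities are

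$$
\psi(w)=(\tau_{tt},\tau_{ti},j_t)=(-\tfrac34f_4,\ \beta_{4i},\ j_t).
$$

The brane (2.3) corresponds to an element $w_b\in\mathsf X$. Let $L$ be the linearisation of $\mathcal P$ about it at $\epsilon=0$.

**Lemma 2.** *The map $(L,\psi):\mathsf X\to\mathsf Z\times\mathbb C^5$ is an isomorphism.*

*Proof.* By (3.2), the linearised equations are

$$
\begin{aligned}
(r^2\sigma')'&=S_1, & (r^3V_0\pi')'&=S_4,\\
(r^3\delta A_v'+3\sqrt3q\sigma)'&=S_2, & (r^5\delta\beta_i'+4\sqrt3q\,\delta A_i)'&=S_5,\\
\big(r^4\delta f+V_0(r^3\sigma)'\big)'-\Big(12r^3-\frac{6q^2}{r^3}\Big)\sigma+\frac{4q}{\sqrt3}\delta A_v'&=S_3, & (rV_0\delta A_i'+\sqrt3q\,\delta\beta_i)'&=S_6 .
\end{aligned}
$$

A source in $\mathsf Z$ means $S_1=O(r^{-9/2})$ and $S_2,\dots,S_6=O(r^{-3/2})$.

The equations on the left are integrated in turn from infinity. The only free constants allowed in $\mathsf X$ are $j_t$ and $f_4$. In the tensor sector, holomorphy at $r=1$ and decay at infinity force

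$$
\pi=-\int_r^\infty\frac{d\rho}{\rho^3V_0}\int_1^\rho S_4 .
$$

In the vector sector put $P=r^5\delta\beta_i'+4\sqrt3q\,\delta A_i$. Then $P=-4\beta_{4i}-\int_r^\infty S_5$, and

$$
(rV_0\delta A_i')'-12q^2r^{-5}\delta A_i=\tilde S\equiv S_6-\sqrt3q\,r^{-5}P .
$$

The homogeneous equation has the solution $Q=1-3q^2/(2mr^2)$, which is positive for $r\ge1$ because $q^2<2$. This solution does not decay, and every independent one has a logarithm at $r=1$. The unique admissible solution is therefore

$$
\delta A_i=-Q\int_r^\infty\frac{d\rho}{\rho V_0Q^2}\int_1^\rho Q\tilde S .
$$

A zero of $Q$ is an ordinary point of the differential equation, so this solution continues holomorphically to all of $\Omega$. One more integration gives $\delta\beta_i$.

These integrals have the asymptotics required in $\mathsf X$, and the equations bound their highest derivatives. The map is thus bounded and bijective, so its inverse is bounded. ∎

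### 4.3 Control of all orders

Consider formal series $y=\sum y_{n,\alpha}\,\epsilon^nx^\alpha/\alpha!$ with coefficients in a Banach space, where $\alpha=(\alpha_0,\vec\alpha)$. For small $\eta>0$ set

$$
\|y\|_\eta=\sum_{n,\alpha}\frac{\eta^{3n+2\alpha_0+|\vec\alpha|}}{(n+|\alpha|)!}\,\|y_{n,\alpha}\| . \tag{4.2}
$$

This norm is submultiplicative, because $\binom{\alpha}{\alpha'}\le\binom{n+|\alpha|}{n'+|\alpha'|}$ for $\alpha'\le\alpha$ and $n'\le n$. Holomorphic maps between Banach spaces can therefore be applied to series of small norm. A function holomorphic near $(x,\epsilon)=0$ differs from its value there by $O(\eta)$.

The operators $\epsilon\partial_\mu$ and $\int_0^t\partial_i$ preserve $n+|\alpha|$. Comparing powers of $\eta$ gives the operator bounds

$$
\|\epsilon\partial_\mu\|\le\eta,\qquad \Big\|\int_0^t\partial_i\Big\|\le\eta,\qquad \Big\|\int_0^t\Big\|\le\eta^2 . \tag{4.3}
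$$

Finally, $\sum_\alpha(n+|\alpha|)!\,\zeta^\alpha/\alpha!=n!\,(1-\sum_\mu\zeta_\mu)^{-n-1}$. Hence the coefficient $y_n(x)$ of $\epsilon^n$ is holomorphic for $|x^\mu|<\eta^2/8$, and there

$$
\|y_n(x)\|\le2\|y\|_\eta\,K_0^n\,n!\,,\qquad K_0=2\eta^{-3}. \tag{4.4}
$$

Now put $\Phi=\Phi_{\rm loc}+w$ and $w=w_b+y$. By property (b),

$$
\mathcal P(\Phi_{\rm loc}+w)=\mathcal P(\Phi_{\rm loc})+Iw+\text{remainder}.
$$

The remainder is $O(z^5)$ in the Einstein equations and $O(z^3)$ in the Maxwell equations. For instance, $\delta A$ enters the former at order $z^2\cdot z\cdot z^2$. By (4.1), $I$ annihilates the leading terms allowed in $\mathsf X$.

It follows that $\mathcal P$ is a holomorphic $\mathsf Z$-valued function of $x$, $\epsilon$ and the $\mathsf X$-valued arguments $y$, $\epsilon\partial y$, $\epsilon^2\partial^2y$. It vanishes when all these arguments vanish. Using (4.3), one obtains

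$$
\mathcal P=Ly+\mathcal N(y),\qquad \|\mathcal N(0)\|_\eta\le C\eta,
$$

where $\mathcal N$ has Lipschitz constant at most $C(\eta+\rho)$ on the ball $\|y\|_\eta\le\rho$.

Lemma 2 and the contraction principle now apply. For every series $\psi$ close to $\psi_b=\psi(w_b)$, the main equations have a solution $w[\psi]$ with densities $\psi$. It is Lipschitz in $\psi$, uniformly in $\eta$, and

$$
\|w[\psi]-w_b\|_\eta\le C(\eta+\|\psi-\psi_b\|_\eta).
$$

This is the nonlinear constitutive relation to all orders.

### 4.4 The formal horizon

A hypersurface $r=r_H(x)$ is null if

$$
V-2Dr_H+\epsilon^2G^{ij}\partial_ir_H\,\partial_jr_H=0\qquad\text{at }r=r_H . \tag{4.5}
$$

The left side is a holomorphic function of $x$, $\epsilon$, $w$, $r_H$ and $\epsilon\partial r_H$. At the brane its derivative with respect to $r_H$ is $4\pi T\ne0$. The same contraction argument gives a solution with $\|r_H-1\|_\eta\le C(\eta+\|w-w_b\|_\eta)$.

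## 5 Holography

It remains to impose the constraints. Consider a surface of constant large $r$, with unit normal $n$, induced metric $H$, induced derivative $\mathcal D$ and extrinsic curvature $\mathcal K$. The constraints are the Codazzi equation and the Gauss law:

$$
\begin{aligned}
\mathcal C_\mu&=\sqrt{GV}\,\big(\mathcal D^\nu\mathcal K_{\mu\nu}-\mathcal D_\mu\mathcal K-2n^AF_{A\nu}F_\mu{}^\nu\big),\\
\mathcal C&=\epsilon\partial_\mu(\sqrt GF^{r\mu})+\text{Chern–Simons term}.
\end{aligned}
$$

With $\hat H=z^2H$ one has $\mathcal K^\mu{}_\nu=\sqrt f\,(\delta^\mu_\nu-\frac12\hat H^{\mu\rho}\theta\hat H_{\rho\nu})+O(\epsilon z)$. To leading order, adding $w$ to $\Phi_{\rm loc}$ therefore changes $\mathcal K^\mu{}_\nu$ by $-2z^4\tau^\mu{}_\nu$, and it changes $F^{r\mu}$ by $-2z^3j^\mu$. All other changes in the constraints vanish as $z\to0$.

The same formulae identify the stress tensor and the current conjugate to $a$:

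$$
T_{\mu\nu}=\frac{\tau_{\mu\nu}}{4\pi G_N},\qquad J_\mu=\frac{j_\mu}{2\pi G_N},
$$

up to terms that depend only on the sources and are polynomial in $\epsilon$.

By Lemma 1, the constraints of $\Phi_{\rm loc}+w[\psi]$ have limits at the boundary, and hence so do those of $\Phi_{\rm loc}$. The latter are finite sums of powers of $z$ and $\log z$, polynomial in $\epsilon$, plus terms that tend to zero. Their singular terms must therefore vanish.

Their limits are divisible by $\epsilon^2$. Indeed, every term contains a boundary derivative, and the part linear in $\epsilon$ is evaluated on $\Phi_\partial$, where it has no $z^0$ term.

Thus for any $w$ with the asymptotics of $\mathsf X$, formal or not, the limits of the constraints vanish exactly when

$$
\nabla^\nu\tau_{\mu\nu}-2(da)_{\mu\nu}j^\nu=s_\mu(x,\epsilon),\qquad \nabla_\mu j^\mu=s(x,\epsilon). \tag{5.1}
$$

Here $\nabla$ is the connection of $h$. The terms $s_\mu$ and $s$ are fixed by the sources, analytic in $x$, polynomial in $\epsilon$, and zero at $\epsilon=0$.

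These are the conservation laws of hydrodynamics. They have the form $\partial_t\psi=\partial_i(\Gamma^iw)+\Gamma w+\tilde s$, where $\Gamma^i(x)$ and $\Gamma(x)$ are analytic families of bounded linear maps on $\mathsf X$. With the initial condition they become

$$
\psi=\psi_{\rm in}+\int_0^t\big(\partial_i(\Gamma^iw[\psi])+\Gamma w[\psi]+\tilde s\big).
$$

By (4.3) this is a contraction for small $\eta$, with $\|\psi-\psi_b\|_\eta=O(\eta)$. Lemma 1 gives all the field equations, and (4.4) gives the bounds in Theorem 1. Their sharpness is proved in appendix B.

The solution is unique among all formal series with constant term $w_b$. The reason is that the fixed point equations determine each coefficient from those of lower weight $3n+2\alpha_0+|\vec\alpha|$.

At order $\epsilon^0$, slightly boosted branes written in the gauge (3.1) form a five-parameter family of solutions in $\mathsf X$. By uniqueness, $\Phi_0$ is such a brane at each $x$, and (5.1) reduces to the equations of the ideal charged fluid. The series is thus the fluid-gravity expansion with the fluid variables also expanded in $\epsilon$, as in [8]. Its gauge differs from that of [5] in that the null geodesics leave the boundary along $\partial_t$ rather than along the fluid velocity.

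## 6 The exact solution

### 6.1 Optimal truncation

Fix a small $\eta$ and truncate $w$ and $r_H$ at order $N$. For complex $|\epsilon|\le1/(2K_0N)$, the bound (4.4) and the inequality $\sum_{n\le N}n!\,(2N)^{-n}\le2$ show that $\bar w-w_b$ and $\bar r_H-1$ are $O(\eta)$.

On a smaller polydisc in $x$, the residuals of (2.1) and (4.5) are then holomorphic in $\epsilon$, bounded uniformly in $N$, and have a zero of order $N+1$ at $\epsilon=0$. Take $c_0=1/(2eK_0)$ and $N=\lfloor c_0/\epsilon\rfloor$. The Schwarz lemma shows that the residuals are $O(\vartheta)$, where

$$
\vartheta=e^{-c_0/\epsilon}.
$$

For the main equations this holds in the norm of $\mathsf Z$. For the others it holds on compact subsets of $\Omega$. Cauchy's estimates give the same bounds for derivatives, on slightly smaller domains.

Equations (5.1) are linear in $\tau$ and $j$, with coefficients independent of $\epsilon$ and polynomial right sides. For large $N$ the truncations $\bar\tau$ and $\bar j$ therefore solve them exactly.

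For the rest of the article, replace $r$ by $r-\bar r_H(x)+1$. This preserves the form (3.1) and the residual estimates. The new $V$ at $r=1$ is the left side of (4.5), so

$$
\bar f=(1-z)f_1(z,x)+O(\vartheta),\qquad f_1=\frac{f_0}{1-z}+O(\eta). \tag{6.1}
$$

In particular $f_1$ is bounded away from zero on $0<z\le z_1$.

### 6.2 From the boundary to the horizon

Let $d=e^{-c_1/\epsilon}$, with $c_1\ll c_0$ to be chosen. The first step is to find an exact solution $\bar\Phi+\delta\Phi$ for $0<z\le1-d$.

By (3.2) and property (a), the main equations can be solved for their highest radial derivatives. The equations for $\mathcal E_{rr}$, $\mathcal E_{ri}$ and $M^v$ give ${\rm tr}\,G^{-1}G''$, $\beta''$ and $E'$. The trace of $\mathcal E_{ij}$ gives $V'$, after division by $\nabla\cdot\ell\neq0$. The remaining equations give $VG''$ and $VA_i''$. With $\Psi=(\gamma,\beta,A)$, the system becomes

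$$
f\,\theta\,(\theta\Psi,\ f)=\mathcal G .
$$

Here $\mathcal G$ is analytic in $z,\Psi,f,\theta\Psi,z\epsilon\partial\Psi$, and affine in $z\epsilon\partial\theta\Psi$ and $z^2\epsilon^2\partial^2\Psi$. Subtracting the same equation for $\bar\Phi$ gives

$$
(\bar f+\delta f)\,\theta(\theta\delta\Psi,\ \delta f)=\mathcal G-\bar{\mathcal G}-\delta f\;\theta(\theta\bar\Psi,\ \bar f)+\text{residual}. \tag{6.2}
$$

Let $Y$ consist of $\delta\Psi$, $\theta\delta\Psi$, $z\epsilon\partial\delta\Psi$ and $\delta f$, with metric entries divided by $z^4$ and gauge field entries divided by $z^2$. Use the variable $s=\log\frac z{1-z}$, so that $\partial_s=(1-z)\theta$.

By (6.1), the ratio $(1-z)/(\bar f+\delta f)$ is bounded when $|Y|<c(1-z)$ and $z\le1-d$. On this set (6.2) becomes a first order system

$$
\partial_sY=\Lambda Y+\epsilon B^\mu(s,x,Y)\,\partial_\mu Y+B(s,x,Y)\,Y+S, \tag{6.3}
$$

$$
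|B^\mu|+|B|\le Kz,\qquad |S|\le K\vartheta z^{1/2},
$$

with $K$ independent of $c_1$. The factors of $z$ come from property (b), as in section 4.3.

The matrix $\Lambda$ is constant. Its eigenvalues are the roots in (4.1) minus the weight 4 or 2, together with $-3$ and $-1$ from the entries $z\epsilon\partial\delta\Psi$. None is positive, so there is a norm in which $|e^{s\Lambda}|\le e^{s/8}$ for $s\ge0$.

Apply Lemma 3 of appendix A, starting at $s=-\infty$. Since $\int z\,ds=\log\frac1{1-z}\le c_1/\epsilon$, the loss in the radius of analyticity in $x$ is $O(c_1)$. The resulting bound is

$$
|Y|\le C\vartheta\,z^{1/2}(1-z)^{-K}. \tag{6.4}
$$

For small $c_1$ this stays far below $c(1-z)$, so the solution exists up to $z=1-d$ on a fixed polydisc. The entries of $Y$ representing $z\epsilon\partial\delta\Psi$ do equal that expression. The difference, before division by the weights, solves $\theta u=u$ and is $o(z)$, so it vanishes.

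The correction $\delta\Phi$ is $O(z^{9/2})$ in the metric and $O(z^{5/2})$ in the gauge field. By (6.3), the same holds for its $\theta$- and $x$-derivatives. After undoing the shift of $r$, for real $x$, the solution therefore has the coefficients $\bar\tau$ and $\bar j$. These satisfy (5.1), so by Lemma 1 all the field equations hold.

### 6.3 Across the horizon

Let $\chi(z)$ be a smooth cutoff on the scale $d$, equal to 1 for $z\le1-2d$ and to 0 for $z\ge1-d$. Put $\check\Phi=\bar\Phi+\chi\,\delta\Phi$.

Each $z$-derivative of $\chi$ or of $\delta\Phi$ costs at most a factor $C/d$. Fix $c_1$ so small that $\chi\,\delta\Phi$ is $O(\vartheta^{1/2})$ together with $k+10$ derivatives. Then $\check\Phi$ solves (2.1) exactly for $z\le1-2d$, and up to $O(\vartheta^{1/2})$ for $z\le z_1$. It is still holomorphic in $x$.

**Initial data.** The function $\mathsf t=v+z$ is a time function, since its gradient has squared norm $z^2(f-2)<0$. Let $\Sigma$ be the slice $\mathsf t=-t_0/\epsilon$, with $t_0$ small.

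On $\Sigma$ the fields $\check\Phi$ induce a metric $g_\Sigma$, a momentum $p^{ab}=\mathcal K^{ab}-\mathcal Kg_\Sigma^{ab}$ and an electric field $E^a$. Replace these by

$$
e^{2\varphi}g_\Sigma,\qquad p^{ab}+\nabla^a\zeta^b+\nabla^b\zeta^a,\qquad E^a+\nabla^a\omega .
$$

The Hamiltonian, momentum and Gauss constraints become a second order system for $(\varphi,\zeta,\omega)$. Up to non-zero factors, the principal parts are $\Delta\varphi$, $\Delta\zeta^b+\nabla^b\nabla\cdot\zeta$ and $\Delta\omega$. The system is elliptic, so it can be solved for the second $z$-derivatives.

In terms of the unknowns and their derivatives $\partial_z$ and $\epsilon\partial_i$, the system has the form (6.3) with $s=z$, $\Lambda=0$ and bounded coefficients. Its source is $O(\vartheta^{1/2})$ and vanishes for $z\le1-2d$. Lemma 3, started at $z=\frac12$, gives a solution up to $z_1$. This solution is $O(\vartheta^{1/2})$, as are its first $k+6$ derivatives by the equation, and it vanishes for $z\le1-2d$. The modified data satisfy the constraints exactly.

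**Evolution.** Put $W=(g-\check g,\ A-\check A)$ and impose the gauge conditions

$$
g^{AB}(\Gamma^C_{AB}-\check\Gamma^C_{AB})=0,\qquad g^{AB}\check\nabla_A(A-\check A)_B=0 .
$$

The reduced equations are quasilinear wave equations,

$$
g^{AB}\frac{\partial^2W}{\partial X^A\partial X^B}=\mathcal Q(W,\partial W)+\check S,\qquad \mathcal Q(0,0)=0, \tag{6.5}
$$

where $X^A=(z,X^\mu)$ and $\check S$ is the residual of $\check\Phi$. For $\frac12\le z\le z_1$ the coefficients and their derivatives, to the orders used below, are bounded uniformly in $\epsilon$.

The initial lapse, shift and normal component of $A$ are taken from $\check\Phi$, and their time derivatives are fixed by the gauge conditions. The data for $W$ are then $O(\vartheta^{1/2})$ and vanish for $z\le1-2d$.

The following standard facts [19] are used. Smooth data for (6.5) have a unique smooth local development, with finite speed of propagation. The development continues while $(W,\partial_{\mathsf t}W)$ stays small in $H^l\times H^{l-1}$ with $l\ge4$. The energy inequality holds on regions whose future boundary is spacelike. The gauge conditions propagate if they and the constraints hold initially, because (2.2) gives linear homogeneous wave equations for their violation.

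Consider the region

$$
|\epsilon\mathsf t|\le t_0,\qquad z\le z_1,\qquad |\vec x|\le\rho-K(\epsilon\mathsf t+t_0),
$$

with $\rho$ small, $K$ large and $4Kt_0<\rho$. Its future boundary is spacelike. For the face $z=z_1$ this holds because $f<0$ there.

The key point is that $W$ never approaches the conformal boundary. By (6.1) and (6.4), $\check f\le K(1-z)$ for $z\le1-d$. The gradient of $\log(1-z)-Kv$ therefore has squared norm

$$
z^2\left(\frac{\check f}{(1-z)^2}-\frac{2K}{1-z}\right)<0 .
$$

Let $v_0=-t_0/\epsilon-z_1$, the smallest value of $v$ in the region. The set

$$
1-z\ \ge\ 2d\,e^{K(v-v_0)}
$$

then has a spacelike future boundary, and both $\check S$ and the data for $W$ vanish in it. By uniqueness, $W=0$ there. If $2Kt_0<c_1$ and $\epsilon$ is small, this set contains all points of the region with $z\le\frac34$.

At each time step one may therefore solve (6.5) for $z\ge\frac12$ only, and extend $W$ by zero. The slices have volume $O(\epsilon^{-3})$ and uniform Sobolev constants. As long as the left side below remains small, the energy inequality and Gronwall's lemma give

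$$
\|W\|_{H^{k+3}}+\|\partial_{\mathsf t}W\|_{H^{k+2}}\le C\epsilon^{-3/2}\,\vartheta^{1/2}\,e^{Ct_0/\epsilon}.
$$

For small $t_0$ the right side is exponentially small. The solution thus exists in the whole region, which contains $\{r>r_*,\ x\in U\}$ for a fixed neighbourhood $U$.

Sobolev embedding, together with (6.5) for the time derivatives, proves part 2 of Theorem 2. Near the boundary the solution is that of section 6.2, which proves part 1.

By Theorem 1, the terms of orders $n+1,\dots,N$ sum to $O(\epsilon^{n+1})$. Truncation at any fixed order $n$ therefore approximates the exact solution with error $O(\epsilon^{n+1})$.

## 7 Causal structure of the dual geometry

Let $e^{-c_2/\epsilon}$, with $c_2<c_0$, bound the error in part 2, and take $c<c_2$. In the shifted coordinate the truncated horizon is at $r=1$.

Suppose first that $r\le1-e^{-c/\epsilon}$. By (6.1), the exact metric satisfies

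$$
r^{-2}g^{rr}=\bar f+O(e^{-c_2/\epsilon})<0 .
$$

The surfaces of constant $r$ are thus spacelike, and $r$ decreases along every future-directed causal curve. No signal from this region reaches the boundary.

Suppose next that $r\ge1+e^{-c/\epsilon}$, and consider the vector field $\bar D+\frac14\bar V\partial_r$. Its squared norm in $z^2\bar g$ is $-\bar f/2$, which dominates the error. It is therefore timelike for the exact metric as well.

Along its integral curves $dz/dv=-\bar f/4$. By (6.1) they reach $z=0$ within a time $\Delta v\le C(1+c/\epsilon)$, during which $x$ changes by at most $C(\epsilon+c)$. For small $c$, curves starting over a smaller neighbourhood $U'$ remain over $U$ and reach the boundary. This proves part 3 and completes the proof of Theorem 2.

Over $U'$, the event horizon, defined as the boundary of the past of the conformal boundary $U$, thus lies within $e^{-c/\epsilon}$ of $r=\bar r_H(x)$. No assumption that the flow settles down at late times is required.

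## 8 Conclusions

The gravity dual of charged plasma, previously known as a formal expansion, exists as an exact solution of the field equations. The expansion grows at most factorially, and its optimal truncation gives the metric, the gauge field and the event horizon up to exponentially small errors. The results hold for every Chern–Simons coupling and every non-extremal charge, and they include the uncharged case.

The theorems have definite limits. The data must be analytic, and the region $U$ may be small, although its size in thermal units grows like $1/\epsilon$. The constants are not uniform as $T\to0$ or as $r_*\to r_-$. The gravitational anomaly term of [6] is not included, and no new transport coefficients are evaluated in closed form.

It is also not claimed that generic initial data relax to the solutions constructed here. That would require stability of the brane, which fails at large $\kappa$ [20] and was not used above.

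## A A Cauchy–Kovalevskaya estimate

**Lemma 3.** *Consider (6.3) on $[s_0,s_1]$, with $|e^{s\Lambda}|\le e^{s/8}$ for $s\ge0$. Suppose that $B^\mu$, $B$ and $S$ are smooth in $s$ and holomorphic for $|x^\mu|<2R_0$, $|Y|<y_0(s)$, and that there $|B^\mu|+|B|\le b(s)$ and $|S|\le\varsigma(s)$. Put*

$$
y(s)=K\int_{s_0}^s\exp\Big(\frac{s-s'}8+K\int_{s'}^sb\Big)\,\varsigma(s')\,ds' ,
$$

*where $K$ depends only on the dimensions and the norm. If $Ky<y_0$ and $K\epsilon\int_{s_0}^{s_1}b<R_0/2$, there is a smooth solution, holomorphic for $|x^\mu|<R_0/2$, with $|Y|\le y(s)$. The value $s_0=-\infty$ is allowed. Real equations have real solutions.*

*Proof.* For $Y=\sum Y_\alpha x^\alpha$ put $\|Y\|_R=\sum|Y_\alpha|R^{|\alpha|}$. This norm is submultiplicative, and $\|\partial_\mu Y\|_R\le\partial_R\|Y\|_R$. If $R\le R_0$ and $K\|Y\|_R\le y_0$, Cauchy's estimates bound the norms of the coefficients by $Kb$ and that of $S$ by $K\varsigma$.

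Project the equation onto polynomials in $x$ of degree at most $M$. The projection does not increase these norms, and it gives an ordinary differential equation, which is solved with $Y(s_0)=0$. Let $R(s)=R_0-K\epsilon\int_{s_0}^sb$. The upper right derivative of $\|Y\|_{R(s)}$ is at most

$$
(\dot R+K\epsilon b)\,\partial_R\|Y\|_R+(\tfrac18+Kb)\|Y\|_R+K\varsigma .
$$

The first term vanishes, so $\|Y\|_{R(s)}\le y(s)$ on the whole interval, uniformly in $M$.

By the theorems of Montel and Arzelà–Ascoli, a subsequence converges to a solution as $M\to\infty$. The equation shows that it is smooth in $s$. The same compactness argument handles $s_0\to-\infty$. ∎

## B Factorial growth

Take $q=0$, a flat boundary, plasma initially homogeneous and at rest, and

$$
a=\alpha\,\frac t{1-t}\,dx^1 .
$$

Let $p_n(\alpha)$ be the coefficient of $\epsilon^n$ in $j_1$ at $x=0$, computed in the full nonlinear theory. The construction in sections 4 and 5 is holomorphic in $\alpha$ and uniform for $|\alpha|<2$. Hence $p_n$ is holomorphic there, with $|p_n|\le C^{n+1}n!$.

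At linear order in $\alpha$ the metric is unchanged. With $\lambda$ standing for $\epsilon\partial_t$, the Maxwell equation for $u=A_1$ is

$$
z(1-z^4)u_{zz}-(1+3z^4)u_z+\lambda(u-2zu_z)=0 . \tag{B.1}
$$

For small $\lambda$, let $u$ be the solution regular at $z=1$ with $u(0)=1$, and let $\sum g_n\lambda^n$ be its coefficient of $z^2$. The $n$-th derivative of $t/(1-t)$ at $t=0$ is $n!$, so $p_n'(0)=g_n\,n!$ for large $n$.

The series $\sum g_n\lambda^n$ is not entire. To see this, note that the Frobenius solutions at $z=0$ are entire in $\lambda$. If the series were entire, $u$ would extend to an entire family of solutions on $0<z<1$ with $u(0)=1$.

The exponents at $z=1$ are $0$ and $-\lambda/2$. The regular solution $u_H$ with $u_H(1)=1$ is therefore holomorphic in $\lambda$ away from $-2,-4,\dots$. The Wronskian of $u$ and $u_H$ vanishes for small $\lambda$, and hence throughout that domain.

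At $\lambda=-2-2i$, however, $u_H$ is proportional to the known quasinormal mode [21]

$$
z^2(1+z)^{-1-i}(1+iz)^{-1+i}.
$$

This function obeys $z(1+z)(1+iz)u_z=2u$, from which (B.1) is checked directly. It vanishes at $z=0$, contradicting $u(0)=1$. Hence $\limsup|g_n|^{1/n}>0$.

The functions $n^{-1}\log(|p_n|/n!)$ are subharmonic and uniformly bounded above on $|\alpha|<2$. Such a sequence either tends to $-\infty$ locally uniformly, or has a finite upper limit outside a polar set [22]. The first alternative is excluded by Cauchy's estimate $\max_{|\alpha|\le1}|p_n|\ge|g_n|\,n!$. A polar set meets the real line in a set of measure zero, so

$$
\limsup_{n\to\infty}\big(|p_n(\alpha)|/n!\big)^{1/n}>0
$$

for almost every real $\alpha\in(-2,2)$. The nonlinear expansion thus diverges factorially at finite amplitude, which completes the proof of Theorem 1.
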